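\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Duh}{\mathcal{D}}
\newcommand{\Rad}{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Scattering for the radial cubic NLS in 2D]
{A short proof of scattering for the radial cubic nonlinear Schr\"odinger equation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Killip, Tao, and Visan proved that radial $L^2_x(\R^2)$ solutions of $iu_t+\Delta u=\pm|u|^2u$ are global and scatter,
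assuming in the focusing case that the mass lies below that of the ground state.  We give a short proof of their theorem.
It applies the virial identity once, without truncation, to the difference between the solution and an explicit wave
that carries its radiation.  The argument needs no concentration compactness, Littlewood--Paley theory, or bootstrap,
and it yields polynomial spacetime bounds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the long-time behaviour of the equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u):=\mu|u|^2u,\qquad u(0)=u_0\in L^2_x(\R^2),
\end{equation}
where $\mu=+1$ (\emph{defocusing}) or $\mu=-1$ (\emph{focusing}).  The rescaling
$u\mapsto\lambda u(\lambda^2t,\lambda x)$ maps solutions to solutions and does not change the \emph{mass}
$$
M(u(t)):=\int_{\R^2}|u(t,x)|^2\,dx,
$$
so the problem is posed at its critical regularity.

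\subsection{The Cauchy problem}

We use the same class of solutions as \cite{KTV}.

\begin{definition}[Solution]
Let $I$ be an interval.  We call $u:I\times\R^2\to\C$ a \emph{solution} if it belongs to
$C^0_tL^2_x\cap L^4_{t,x}$ on $J\times\R^2$ for each compact interval $J\subset I$ and
\begin{equation}\label{duhamel}
u(t)=e^{i(t-t_0)\Delta}u(t_0)-i\int_{t_0}^te^{i(t-s)\Delta}F(u(s))\,ds\qquad\text{for all }t_0,t\in I.
\end{equation}
\end{definition}

By the work of Cazenave and Weissler, the global behaviour of a solution is decided by one spacetime norm.

\begin{theorem}[Local theory, \cite{CW,Caz}]\label{T:local}
Each $u_0\in L^2_x(\R^2)$ gives rise to a unique solution $u$ of \eqref{nls} on a maximal open interval $I\ni0$.
Its mass is constant in time, and it is radial if $u_0$ is.  If $\|u\|_{L^4_{t,x}(I\times\R^2)}<\infty$, then $I=\R$ and
$u$ \emph{scatters}: there are $u_\pm\in L^2_x(\R^2)$ with
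$$
\|u(t)-e^{it\Delta}u_\pm\|_{L^2_x}\to0\quad\text{as }t\to\pm\infty.
$$
\end{theorem}

\subsection{The scattering problem}

Let $Q$ be the \emph{ground state}, that is, the positive radial Schwartz solution of $\Delta Q+Q^3=Q$; it is unique by
\cite{Kwong}.  The standing wave $e^{it}Q$ solves the focusing equation and does not scatter.  Below its mass, the energy
$$
E(\phi):=\int_{\R^2}\tfrac12|\nabla\phi|^2+\tfrac\mu4|\phi|^4\,dx
$$
is coercive, by the following inequality of Weinstein.

\begin{theorem}[Sharp Gagliardo--Nirenberg, \cite{Weinstein}]\label{T:GN}
For every $\phi\in H^1_x(\R^2)$,
\begin{equation}\label{GN}
\frac12\int_{\R^2}|\phi|^4\,dx\leq\frac{M(\phi)}{M(Q)}\int_{\R^2}|\nabla\phi|^2\,dx.
\end{equation}
\end{theorem}

Killip, Tao, and Visan \cite{KTV} showed that radial solutions scatter for every mass when $\mu=+1$, and for mass below
$M(Q)$ when $\mu=-1$.  Their proof follows the compactness and rigidity scheme of Kenig and Merle \cite{KM}.  It starts
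from a counterexample of minimal mass \cite{Keraani,TVZ:compact} and extracts from it a solution of one of three special
types.  Each type is shown to be smooth and is then excluded by conservation of energy or by a truncated virial identity.
Radial data in higher dimensions were treated in \cite{TVZ,KVZ}.  In dimensions four and higher, Li and Zhang \cite{LZ}
removed the need for the three cases.

Dodson \cite{Dodson:2d,Dodson:foc} then dispensed with the symmetry assumption for both signs.  He also works with a
minimal counterexample, for which he proves long-time Strichartz estimates and frequency-localized interaction Morawetz
inequalities.  Recently, Wang \cite{Wang} gave a proof in the defocusing case that needs neither symmetry nor profile
decompositions.  It is a bootstrap which couples a frequency-truncated energy to the bilinear virial estimates of
Planchon and Vega \cite{PV}.  For radial $H^1_x$ data and mass-supercritical nonlinearities, short virial proofs of
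scattering were found by Dodson and Murphy \cite{DM} and by Arora, Dodson, and Murphy \cite{ADM}; these make essential use
of the finiteness of the energy.

\subsection{Main result}

We reprove the main theorem of \cite{KTV}, for both signs and in a quantitative form.

\begin{theorem}\label{T:main}
Let $u_0\in L^2_x(\R^2)$ be radial, and if $\mu=-1$ assume that $M(u_0)<M(Q)$.  Then the maximal solution of \eqref{nls}
is global and scatters in both time directions.  Moreover, for an absolute constant $C$,
\begin{equation}\label{main bound}
\int_\R\int_{\R^2}|u|^4\,dx\,dt\leq
\begin{cases}
C\,\bigl(1+M(u_0)\bigr)^{7}&\text{if }\mu=+1,\\[0.5ex]
C\,\bigl(M(Q)-M(u_0)\bigr)^{-6}&\text{if }\mu=-1.
\end{cases}
\end{equation}
\end{theorem}

\begin{remarks}
1. Apart from Theorems~\ref{T:local} and~\ref{T:GN}, we quote only classical facts: the $L^4_{t,x}$ Strichartz inequality,
the Riesz--Thorin and Hardy--Littlewood--Sobolev theorems, and the decay of the Bessel function $J_0$.

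2. The argument of \cite{KTV} gives no explicit bound, and we know of no earlier polynomial one.  We do not claim that the
exponents in \eqref{main bound} are sharp.

3. Radial symmetry is essential to our method, which does not recover the non-radial results of
\cite{Dodson:2d,Dodson:foc,Wang}.
\end{remarks}

\subsection{Reduction to waves without radiation}

For smooth decaying solutions one has the virial identity (see \cite{Glassey})
$$
\frac{d}{dt}\im\int_{\R^2}\bar u\,x\cdot\nabla u\,dx=4E(u).
$$
For $L^2_x$ solutions neither side is defined.  Even for smooth solutions, the integral on the left grows as waves travel
to or from spatial infinity.  Both obstacles disappear once the radiation is subtracted from $u$, and the subtraction is a
purely linear matter.

For a forcing term $G$ in $L^{4/3}_{t,x}(\R\times\R^2)$ or $L^1_tL^2_x(\R\times\R^2)$, put
$$
\Duh G(t):=-i\int_{-\infty}^te^{i(t-s)\Delta}G(s)\,ds
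\quad\text{and}\quad
\Rad G:=\int_\R e^{-is\Delta}G(s)\,ds.
$$
The wave $\Duh G$ vanishes in the distant past and approaches $-ie^{it\Delta}\Rad G$ in the distant future, so $\Rad G$
records the radiation that $G$ produces.  We measure waves in the scale-invariant norm
$$
\|w\|_{S(J)}:=\|w\|_{L^\infty_tL^2_x(J\times\R^2)}+\|w\|_{L^4_{t,x}(J\times\R^2)}
+\bigl\||x|^{1/3}w\bigr\|_{L^6_{t,x}(J\times\R^2)},
$$
and we abbreviate $S(\R)$ to $S$.

\begin{theorem}[Virial identity modulo radiation]\label{T:linear}
Let $G\in L^{4/3}_{t,x}(\R\times\R^2)$ be radial, with $|x|G\in L^2_{t,x}(\R\times\R^2)$.  Then there is a radial function
$v$ with $\|v\|_S+\|\nabla v\|_{L^2_{t,x}}<\infty$ such that
\begin{equation}\label{lin close}
\|\Duh G-v\|_S\lesssim\|\Rad G\|_{L^2_x}
\end{equation}
and
\begin{equation}\label{lin virial}
\Bigl|\,\|\nabla v\|_{L^2_{t,x}}^2+\re\int_\R\int_{\R^2}\overline G\,(x\cdot\nabla v+v)\,dx\,dt\,\Bigr|
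\lesssim\|\Rad G\|_{L^2_x}\|\nabla v\|_{L^2_{t,x}}.
\end{equation}
\end{theorem}

The norms of $G$ and $|x|G$ are assumed finite, but they do not appear on the right of \eqref{lin close} or
\eqref{lin virial}.  Only $\Rad G$ does, and for the nonlinearity of \eqref{nls} this is controlled by conservation of mass.

The principle that a wave without radiation is more regular than expected is not new.  It drives the regularity theorems
of \cite{KTV,KVZ,LZ}, and it appears earlier in Tao's study \cite{Tao:radial} of the non-radiating part of a radial
solution.  Its stationary ancestor is Agmon's theorem \cite{Agmon} on dividing by $|\xi|^2-\tau$ a function whose trace on
the sphere $|\xi|^2=\tau$ vanishes.  Applying an energy-level identity to the smoother part of a rough solution is in the
spirit of Bourgain \cite{Bourgain}.  What we add is that the radiation of an \emph{arbitrary} radial solution can be
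cancelled, at a cost depending only on the mass, by a force that the virial identity tolerates.

\subsection{Outline of the proof}

Section~\ref{S:linear} collects the linear estimates, and Theorem~\ref{T:linear} is proved in Section~\ref{S:radiation}.
There we write down a force $f$ with $\Rad f=\Rad G$, set $v=\Duh(G-f)$, and integrate the virial identity for $v$ over all
time.  No boundary terms survive.

In Section~\ref{S:energy} we take $G$ to be $F(u)$, restricted to a compact time interval $J$.  This splits $u$ as $v+w$,
with $\|w\|_{S(J)}$ bounded in terms of the mass.  Write $K=\|\nabla v\|_{L^2_{t,x}}$.  Replacing $F(u)$ by $F(v)$ in
\eqref{lin virial} produces errors that each contain a factor of $w$, and so grow more slowly than $K^2$.  For fixed mass,
the outcome is
$$
K^2+\tfrac\mu2\|v\|_{L^4_{t,x}(J\times\R^2)}^4=O\bigl((1+K)^{5/3}\bigr).
$$
In Section~\ref{S:bound} we check that the left side is coercive.  This bounds $K$ independently of $J$, and
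Theorem~\ref{T:main} follows.

\section{Notation and linear estimates}\label{S:linear}

The estimates in this section are standard.  We include their short proofs.

\subsection{Conventions}

The constant implicit in $X\lesssim Y$ is absolute unless a subscript says otherwise.  We write $\|\cdot\|_p$ for the
norm of $L^p_x(\R^2)$.  Spacetime norms are over $\R\times\R^2$ when no other domain is specified, and a function of
$(t,x)$ is called radial if it is radial in $x$.  The Fourier transform $\hat\phi$ is taken in $x$ and is unitary, so
$e^{it\Delta}$ has symbol $e^{-it|\xi|^2}$.  We also set
$$
\langle\phi,\psi\rangle:=\re\int_{\R^2}\bar\phi\,\psi\,dx
\quad\text{and}\quad
\Lambda:=x\cdot\nabla+1.
$$
On Schwartz functions $\Lambda$ is antisymmetric, and integration by parts gives
\begin{equation}\label{pohozaev}
\langle-\Delta\phi,\Lambda\phi\rangle=\|\nabla\phi\|_2^2
\quad\text{and}\quad
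\langle F(\phi),\Lambda\phi\rangle=\tfrac\mu2\|\phi\|_4^4.
\end{equation}

\subsection{Radial functions}

We need two forms of the radial lemma of Strauss \cite{Strauss}.

\begin{lemma}[Radial Sobolev inequalities]\label{L:radial}
If $\phi\in H^1_x(\R^2)$ is radial, then
\begin{equation}\label{rad six}
\bigl\||x|^{1/3}\phi\bigr\|_6^6\lesssim\|\phi\|_2^4\,\|\nabla\phi\|_2^2.
\end{equation}
If $\phi\in C^1(\R^2\setminus\{0\})$ is radial and both $|x|^{-1}\phi$ and $\nabla\phi$ are square integrable, then
\begin{equation}\label{rad sup}
\pi\sup_{x\neq0}|\phi(x)|^2\leq\bigl\||x|^{-1}\phi\bigr\|_2\,\|\nabla\phi\|_2.
\end{equation}
\end{lemma}

\begin{proof}
In both cases $\phi$ is a locally absolutely continuous function of $r=|x|>0$ that tends to zero along some sequence
$r\to\infty$.  Hence
$$
|\phi(r)|^2\leq2\int_r^\infty|\phi|\,|\phi'|\,d\rho=\frac1\pi\int_{|x|>r}|\phi|\,|\nabla\phi|\,\frac{dx}{|x|}.
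$$
Cauchy--Schwarz now gives \eqref{rad sup}, and also $r|\phi(r)|^2\leq\|\phi\|_2\|\nabla\phi\|_2$.  Square the latter and
integrate against $|\phi|^2\,dx$ to obtain \eqref{rad six}.
\end{proof}

By \eqref{GN} and \eqref{rad six}, both sides of the second identity in \eqref{pohozaev} are continuous on the radial
subspace of $H^1_x$.  That identity therefore holds for every radial $\phi\in H^1_x$.

\subsection{Strichartz and smoothing estimates}

The inequality of Strichartz \cite{Strichartz} and its dual read
\begin{equation}\label{strichartz}
\|e^{it\Delta}\phi\|_{L^4_{t,x}}\lesssim\|\phi\|_2
\quad\text{and}\quad
\|\Rad G\|_2\lesssim\|G\|_{L^{4/3}_{t,x}}.
\end{equation}
The weighted part of the $S$ norm is the one-dimensional $L^6$ Strichartz norm in the radial variable.  We estimate it with
the same kernel bound that gives the weighted Strichartz inequality in \cite{KTV}.

\begin{lemma}[Weighted Strichartz]\label{L:free}
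If $\phi\in L^2_x(\R^2)$ is radial, then $\|e^{it\Delta}\phi\|_S\lesssim\|\phi\|_2$.
\end{lemma}

\begin{proof}
Only the weighted norm needs attention.  The map $V\phi(r):=(2\pi r)^{1/2}\phi(r)$ is unitary from the radial subspace of
$L^2_x(\R^2)$ onto $L^2(0,\infty)$, and
$$
\|V\phi\|_{L^6(0,\infty)}^6=4\pi^2\bigl\||x|^{1/3}\phi\bigr\|_6^6.
$$
Averaging $(4\pi it)^{-1}e^{i|x-y|^2/4t}$ over angles shows that the unitary group $U(t):=Ve^{it\Delta}V^{-1}$ has kernel
$$
\frac{(r\rho)^{1/2}}{2it}\,e^{i(r^2+\rho^2)/4t}\,J_0\Bigl(\frac{r\rho}{2t}\Bigr).
$$
This is $O(|t|^{-1/2})$, because $|J_0(z)|\lesssim|z|^{-1/2}$ for real $z$.  By Riesz--Thorin, $U(t)$ maps $L^{6/5}$ to $L^6$
with norm $O(|t|^{-1/3})$.  By Hardy--Littlewood--Sobolev in time, $H\mapsto\int_\R U(t-s)H(s)\,ds$ is then bounded from
$L^{6/5}_{t,r}$ to $L^6_{t,r}$.  This operator is $TT^*$ for $T\psi:=U(t)\psi$, so $T$ is bounded from $L^2_r$ to $L^6_{t,r}$.
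\end{proof}

To pass to Duhamel integrals we use the argument of Christ and Kiselev \cite{CK}, phrased with step functions as in Koch and
Tataru \cite{KochTataru}.

\begin{lemma}[Christ--Kiselev]\label{L:CK}
Let $G$ be radial and belong to $L^{4/3}_{t,x}$ or $L^1_tL^2_x$.  Suppose that $1\leq p\leq2$, that
$0\leq\omega\in L^1(\R)$, and that
$$
\|\Rad(1_JG)\|_2^p\leq\int_J\omega(t)\,dt\quad\text{for every interval }J.
$$
Then $\|\Duh G\|_S\lesssim\|\omega\|_{L^1}^{1/p}$.
\end{lemma}

\begin{proof}
We may assume that $\int\omega=1$.  Write $\Duh G(t)=-ie^{it\Delta}a(t)$, where $a(t):=\Rad(1_{(-\infty,t)}G)$ and
$a(-\infty):=0$.  Repeated bisection gives nested partitions $\mathcal P_n$ of $\R$ into $2^n$ intervals, on each of which
$\omega$ has integral $2^{-n}$.  On each interval of $\mathcal P_n$, let $a_n$ be the value of $a$ at the left endpoint.
Then $a_0=0$ and $\sup_t\|a(t)-a_n(t)\|_2\leq2^{-n/p}$.  On each interval of $\mathcal P_{n+1}$, the difference
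$a_{n+1}-a_n$ is constant and has norm at most $2^{-n/p}$.  Apply Lemma~\ref{L:free} on these $2^{n+1}$ intervals.  Every
time exponent in $S$ is at least $4$, so
$$
\bigl\|e^{it\Delta}\bigl(a_{n+1}(t)-a_n(t)\bigr)\bigr\|_S\lesssim2^{n/4}\,2^{-n/p}\leq2^{-n/4}.
$$
Now sum over $n\geq0$.
\end{proof}

Taking $p=\frac43$ and $\omega(t)=C\|G(t)\|_{4/3}^{4/3}$, we see from \eqref{strichartz} that
\begin{equation}\label{inhom}
\|\Duh G\|_S\lesssim\|G\|_{L^{4/3}_{t,x}}\quad\text{for radial }G.
\end{equation}

The forces that the virial identity tolerates are those with finite norm
$$
\|f\|_Y:=\Bigl(\bigl\||x|f\bigr\|_{L^2_{t,x}}^2+\bigl\||\nabla|^{-1}f\bigr\|_{L^2_{t,x}}^2\Bigr)^{1/2}.
$$
Indeed, applying Cauchy--Schwarz to each of the two terms in $\Lambda v$ gives
\begin{equation}\label{Y dual}
\int_\R|\langle f,\Lambda v\rangle|\,dt\lesssim\|f\|_Y\,\|\nabla v\|_{L^2_{t,x}}.
\end{equation}
Such forces also generate waves in $S$.  This is a dual smoothing estimate of Kato type (compare \cite{KY}), proved in the
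usual way by Plancherel in time and a trace inequality.

\begin{lemma}[Smoothing]\label{L:smoothing}
Let $f\in L^1_tL^2_x$ be radial, with $\|f\|_Y<\infty$.  Assume that $\hat f$ is smooth and that $\hat f$ and
$\nabla_\xi\hat f$ are $O(|t|^{-2})$ as $|t|\to\infty$, locally uniformly in $\xi\neq0$.  Then
$\|\Duh f\|_S\lesssim\|f\|_Y$.
\end{lemma}

\begin{proof}
Given an interval $J$, let $b(\tau,\xi):=\int_Je^{it\tau}\hat f(t,\xi)\,dt$.  For $\xi\neq0$ this function is continuous,
and it is radial and $C^1$ in $\xi$.  The Fourier transform of $\Rad(1_Jf)$ is $b(|\xi|^2,\xi)$.  We use polar coordinates with
$\tau=|\xi|^2$, then \eqref{rad sup} and Cauchy--Schwarz in $\tau$, and finally Plancherel:
$$
\|\Rad(1_Jf)\|_2^2\leq\pi\int_0^\infty\sup_{\xi\neq0}|b(\tau,\xi)|^2\,d\tau
\leq\bigl\||\xi|^{-1}b\bigr\|_{L^2_{\tau,\xi}}\|\nabla_\xi b\|_{L^2_{\tau,\xi}}
\leq\pi\|1_Jf\|_Y^2.
$$
Thus Lemma~\ref{L:CK} applies with $p=2$ and $\omega(t)=\pi\||x|f(t)\|_2^2+\pi\||\nabla|^{-1}f(t)\|_2^2$.
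\end{proof}

\section{Cancelling the radiation}\label{S:radiation}

Here we prove Theorem~\ref{T:linear}.  Until the last paragraph of the proof, $G$ is a radial function in
$C^\infty_c(\R\times\R^2)$.  Then $g:=\Rad G$ is a radial Schwartz function.

Fix once and for all a real function $\beta\in C^\infty_c((0,\infty))$ with $\beta(1)=1$, extended by zero to $\R$.  The
function $\beta(\theta)\hat g(\sqrt\theta\,\xi)$ is Schwartz on $\R\times\R^2$, and therefore so is
$$
\Phi(\sigma,\xi):=\frac1{2\pi}\int_0^\infty e^{-i\sigma(\theta-1)}\beta(\theta)\,\hat g(\sqrt\theta\,\xi)\,d\theta.
$$
By Fourier inversion,
\begin{equation}\label{inversion}
\int_\R e^{i\sigma(\theta-1)}\Phi(\sigma,\xi)\,d\sigma=\beta(\theta)\,\hat g(\sqrt\theta\,\xi);
\quad\text{in particular,}\quad
\int_\R\Phi(\sigma,\xi)\,d\sigma=\hat g(\xi).
\end{equation}
We define the force $f$ and the wave $v$ by
\begin{equation}\label{def f}
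\hat f(t,\xi):=e^{-it|\xi|^2}\,|\xi|^2\,\Phi(t|\xi|^2,\xi)
\quad\text{and}\quad
v:=\Duh G-\Duh f.
\end{equation}
Since $\Phi$ is Schwartz, $\|f(t)\|_2\lesssim_G(1+|t|)^{-3/2}$, so $f\in L^1_tL^2_x$.  For the same reason $\hat f$ is
smooth, and $\hat f$ and $\nabla_\xi\hat f$ decay rapidly in $t$, locally uniformly in $\xi\neq0$.  Both $f$ and $v$ are
radial and depend linearly on $G$.

The size of $f$ is determined by that of $g$ alone.

\begin{lemma}[The cost of cancellation]\label{L:cost}
We have $\|f\|_Y\lesssim\|g\|_2$.
\end{lemma}

\begin{proof}
Write $\hat g(\xi)=\gamma(|\xi|^2)$, so that $\|g\|_2^2=\pi\int_0^\infty|\gamma(\tau)|^2\,d\tau$.  For $\xi\neq0$, the
substitution $\sigma=t|\xi|^2$ and \eqref{inversion} give
$$
b(\tau,\xi):=\int_\R e^{it\tau}\hat f(t,\xi)\,dt=\beta(\theta)\,\gamma(\tau),\qquad\theta:=\tau/|\xi|^2,
$$
which is read as zero when $\tau\leq0$.  For fixed $\tau>0$ we have $|\nabla_\xi\theta|=2\theta/|\xi|$, and the measure
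$|\xi|^{-2}\,d\xi$ becomes $\pi\,d\theta/\theta$.  By Plancherel,
$$
2\pi\|f\|_Y^2=\int_\R\int_{\R^2}\Bigl(|\nabla_\xi b|^2+\frac{|b|^2}{|\xi|^2}\Bigr)\,d\xi\,d\tau
=\|g\|_2^2\int_0^\infty\bigl(4\theta^2\beta'(\theta)^2+\beta(\theta)^2\bigr)\frac{d\theta}\theta.
$$
The last integral is an absolute constant.
\end{proof}

Next we verify that $v$ dies out at both ends of time.  The constants here may depend on $G$, since they serve only to
discard boundary terms.

\begin{lemma}[No radiation]\label{L:decay}
The map $t\mapsto v(t)$ is smooth with values in the Schwartz class, and for all sufficiently large $|t|$,
$$
\|v(t)\|_2^2+\|\Lambda v(t)\|_2^2\lesssim_G|t|^{-1}
\quad\text{and}\quad
\|\nabla v(t)\|_2^2\lesssim_G|t|^{-2}.
$$
In particular, $\nabla v\in L^2_{t,x}$.
\end{lemma}

\begin{proof}
From \eqref{def f} we have, for $\xi\neq0$,
$$
ie^{it|\xi|^2}\hat v(t,\xi)=\int_{-\infty}^te^{is|\xi|^2}\hat G(s,\xi)\,ds-\int_{-\infty}^{t|\xi|^2}\Phi(\sigma,\xi)\,d\sigma.
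$$
The right side is a smooth function of $t$ with values in the Schwartz class, which proves the first claim.

The integral involving $\hat G$ equals $0$ for large negative $t$ and $\hat g(\xi)$ for large positive $t$.  In view of
\eqref{inversion}, when $\pm t$ is large we therefore have
$$
\hat v(t,\xi)=\Psi_\pm(t|\xi|^2,\xi),\quad\text{where}\quad
\Psi_\pm(\sigma,\xi):=-ie^{-i\sigma}\int_\sigma^{\pm\infty}\Phi(\sigma',\xi)\,d\sigma'.
$$
On the half-space $\pm\sigma\geq0$, the function $\Psi_\pm$ and its derivatives decay rapidly.  Applying $\xi\cdot\nabla_\xi$
to $\hat v$ amounts to applying $2\sigma\partial_\sigma+\xi\cdot\nabla_\xi$ to $\Psi_\pm$.  Hence
$$
|\hat v(t,\xi)|+|\xi\cdot\nabla_\xi\hat v(t,\xi)|\lesssim_G\bigl(1+|t||\xi|^2\bigr)^{-2}.
$$
The Fourier transform of $\Lambda v$ is $-(\xi\cdot\nabla_\xi+1)\hat v$, so the stated bounds follow by Plancherel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:linear}]
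Since $\Duh G-v=\Duh f$, Lemmas~\ref{L:smoothing} and~\ref{L:cost} give \eqref{lin close}.

For \eqref{lin virial}, note that $iv_t=-\Delta v+G-f$.  The antisymmetry of $\Lambda$ and \eqref{pohozaev} yield the virial
identity
$$
\frac12\frac d{dt}\langle iv,\Lambda v\rangle=\langle iv_t,\Lambda v\rangle=\|\nabla v\|_2^2+\langle G-f,\Lambda v\rangle.
$$
By Lemma~\ref{L:decay}, $\langle iv,\Lambda v\rangle\to0$ as $t\to\pm\infty$.  Integrating over $\R$, we find
$$
\|\nabla v\|_{L^2_{t,x}}^2+\int_\R\langle G,\Lambda v\rangle\,dt=\int_\R\langle f,\Lambda v\rangle\,dt.
$$
Together with \eqref{Y dual} and Lemma~\ref{L:cost}, this proves \eqref{lin virial}.

It remains to remove the assumption $G\in C^\infty_c$.  Let $X$ be the space of radial functions with finite norm
$\|G\|_X:=\|G\|_{L^{4/3}_{t,x}}+\||x|G\|_{L^2_{t,x}}$.  Radial test functions are dense in $X$: restrict $G$ to
$\{|t|\leq n,\ n^{-1}\leq|x|\leq n\}$ and mollify.  For a test function $G$, the bounds \eqref{lin close},
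\eqref{strichartz}, and \eqref{inhom} give $\|v\|_S\lesssim\|G\|_X$.  Then \eqref{lin virial} and H\"older's inequality give
$$
\|\nabla v\|_{L^2_{t,x}}^2\lesssim\|G\|_X\|\nabla v\|_{L^2_{t,x}}+\|G\|_X^2.
$$
The left side is finite, so
$$
\|v\|_S+\|\nabla v\|_{L^2_{t,x}}\lesssim\|G\|_X.
$$
The linear map $G\mapsto v$ thus extends to all of $X$ with the same bound.  Every term in \eqref{lin close} and
\eqref{lin virial} is now a continuous function of $G\in X$, so both inequalities hold throughout $X$.
\end{proof}

\section{The energy of the regular part}\label{S:energy}

We return to the nonlinear equation.  The next statement holds for either sign of $\mu$ and for any mass.

\begin{proposition}[Decomposition of a solution]\label{P:energy}
Let $u$ be a radial solution of \eqref{nls} on a compact interval $J=[t_0,t_1]$, and put $m:=1+\|u(t_0)\|_2$.  There is a
radial function $v$ on $\R\times\R^2$ with $K:=\|\nabla v\|_{L^2_{t,x}(\R\times\R^2)}<\infty$ such that $w:=u-v$ obeys
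\begin{equation}\label{w bound}
\|w\|_{S(J)}+\|v\|_{L^\infty_tL^2_x(J\times\R^2)}\lesssim m
\end{equation}
and
\begin{equation}\label{energy bound}
\Bigl|K^2+\frac\mu2\int_J\int_{\R^2}|v|^4\,dx\,dt\Bigr|\lesssim m^{7/3}(m+K)^{5/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $G:=1_JF(u)$, which lies in $L^{4/3}_{t,x}$.  By \eqref{duhamel},
\begin{equation}\label{u split}
u(t)=e^{i(t-t_0)\Delta}u(t_0)+\Duh G(t)\quad\text{for }t\in J.
\end{equation}
Lemma~\ref{L:free} and \eqref{inhom} show that $\|u\|_{S(J)}$ is finite, and hence so is
$$
\bigl\||x|G\bigr\|_{L^2_{t,x}}=\bigl\||x|^{1/3}u\bigr\|_{L^6_{t,x}(J\times\R^2)}^3.
$$
Let $v$ be the function provided by Theorem~\ref{T:linear}.  Setting $t=t_1$ in \eqref{u split} and using conservation of
mass, we get
\begin{equation}\label{radiation bound}
\|\Rad G\|_2=\bigl\|e^{-it_1\Delta}u(t_1)-e^{-it_0\Delta}u(t_0)\bigr\|_2\leq2m.
\end{equation}
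On $J$ we have $w=e^{i(t-t_0)\Delta}u(t_0)+(\Duh G-v)$, so Lemma~\ref{L:free} and \eqref{lin close} give
$\|w\|_{S(J)}\lesssim m$.  As $v=u-w$, this proves \eqref{w bound}.

In the rest of the proof, spacetime norms are taken over $J\times\R^2$.  Put $B:=m+K$ and $z:=|v|+|w|$.  For almost every
$t$, the function $v(t)$ is radial and lies in $H^1_x$.  We apply \eqref{GN} and \eqref{rad six} to it, integrate in time,
and use \eqref{w bound} to obtain
\begin{equation}\label{z bounds}
\|z\|_{L^4_{t,x}}\lesssim m^{1/2}B^{1/2}
\quad\text{and}\quad
\bigl\||x|^{1/3}z\bigr\|_{L^6_{t,x}}\lesssim m^{2/3}B^{1/3}.
\end{equation}
Since $|F(u)-F(v)|\lesssim|w|z^2$, H\"older's inequality gives
\begin{align*}
\int_J\bigl|\langle F(u)-F(v),\Lambda v\rangle\bigr|\,dt
&\lesssim\bigl\||x|^{1/3}w\bigr\|_{L^6_{t,x}}\bigl\||x|^{1/3}z\bigr\|_{L^6_{t,x}}^2K+\|w\|_{L^4_{t,x}}\|z\|_{L^4_{t,x}}^3\\
&\lesssim m^{7/3}B^{5/3}+m^{5/2}B^{3/2}.
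\end{align*}
On the other hand, \eqref{lin virial} and \eqref{radiation bound} say that
$$
\Bigl|K^2+\int_J\langle F(u),\Lambda v\rangle\,dt\Bigr|\lesssim mK.
$$
Both right-hand sides are $O(m^{7/3}B^{5/3})$, because $1\leq m\leq B$.  Finally,
$\langle F(v),\Lambda v\rangle=\frac\mu2\|v\|_4^4$ for almost every $t$, by \eqref{pohozaev} and the comment after
Lemma~\ref{L:radial}.  Combining these three facts gives \eqref{energy bound}.
\end{proof}

\section{The spacetime bound}\label{S:bound}

When $\mu=+1$, the left side of \eqref{energy bound} dominates $K^2$.  When $\mu=-1$, Theorem~\ref{T:GN} cannot be used
directly, since our hypothesis concerns the mass of $u$ and that of $v$ might exceed $M(Q)$.  We apply it instead to the part
of $|v|$ above a suitable height, where $w$ contributes little mass.

\begin{lemma}[Coercivity]\label{L:coercive}
Let $0<\delta\leq\frac12$.  If $v\in H^1_x(\R^2)$ and $w\in L^4_x(\R^2)$ satisfy $\|v+w\|_2\leq(1-2\delta)\|Q\|_2$, then
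$$
\tfrac12\|v\|_4^4\leq(1-\delta)\|\nabla v\|_2^2+C\delta^{-5}\|v\|_2^2\,\|w\|_4^4
$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
If $w=0$, this follows from \eqref{GN}.  Otherwise, set
$$
\lambda:=\frac{\|w\|_4^2}{\delta\|Q\|_2}
\quad\text{and}\quad
h:=(|v|-\lambda)_+.
$$
Then $h\in H^1_x$ and $|\nabla h|\leq|\nabla v|$.  Moreover,
$$
h\leq|v+w|+(|w|-\lambda)_+\leq|v+w|+\lambda^{-1}|w|^2,
$$
so $\|h\|_2\leq(1-\delta)\|Q\|_2$.  By \eqref{GN}, $\frac12\|h\|_4^4\leq(1-\delta)^2\|\nabla v\|_2^2$.

We have $|v|=h+\min(|v|,\lambda)$ and $\min(|v|,\lambda)^4\leq\lambda^2|v|^2$.  The elementary inequality
$(a+b)^4\leq(1+\delta)a^4+C\delta^{-3}b^4$, valid for $a,b\geq0$, now gives
$$
\tfrac12\|v\|_4^4\leq(1+\delta)(1-\delta)^2\|\nabla v\|_2^2+C\delta^{-3}\lambda^2\|v\|_2^2.
$$
To finish, insert the value of $\lambda$ and note that $(1+\delta)(1-\delta)\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
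Let $I$ be the maximal interval of existence.  Fix a compact interval $J\subset I$, and let $v$, $w$, $K$, and
$m=1+\|u_0\|_2$ be as in Proposition~\ref{P:energy}.  The $L^4_{t,x}$ norms below are over $J\times\R^2$.

\medskip

{\bf Case I:} $\mu=+1$.  By \eqref{energy bound} and Young's inequality with exponents $\frac65$ and $6$,
$$
K^2+\tfrac12\|v\|_{L^4_{t,x}}^4\leq\tfrac12K^2+Cm^{14}.
$$
As $K$ is finite, this and \eqref{w bound} give
$$
\|u\|_{L^4_{t,x}}^4\lesssim\|v\|_{L^4_{t,x}}^4+\|w\|_{L^4_{t,x}}^4\lesssim m^{14}\lesssim\bigl(1+M(u_0)\bigr)^7.
$$

\medskip

{\bf Case II:} $\mu=-1$.  Now $m\lesssim1$.  Define $\delta\in(0,\frac12]$ by $\|u_0\|_2=(1-2\delta)\|Q\|_2$, so that
$M(Q)-M(u_0)\leq4\delta M(Q)$.  By conservation of mass, Lemma~\ref{L:coercive} applies to $v(t)$ and $w(t)$ for almost every
$t\in J$.  Integrating in time and using \eqref{w bound}, we get
$$
\tfrac12\|v\|_{L^4_{t,x}}^4\leq(1-\delta)K^2+C\delta^{-5}.
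$$
Insert this into \eqref{energy bound} and use Young's inequality again:
$$
\delta K^2\leq C\delta^{-5}+C(1+K)^{5/3}\leq\tfrac\delta2K^2+C'\delta^{-5}.
$$
Thus $K^2\lesssim\delta^{-6}$, and \eqref{z bounds} gives
$$
\|u\|_{L^4_{t,x}}^4\lesssim1+K^2\lesssim\bigl(M(Q)-M(u_0)\bigr)^{-6}.
$$

\medskip

In neither case does the bound depend on $J$.  By monotone convergence it holds on $I\times\R^2$.  Theorem~\ref{T:local} now
shows that $I=\R$ and that $u$ scatters, and the bound just obtained is \eqref{main bound}.
\end{proof}

\end{document}
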